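\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{thmtools,thm-restate}
\usepackage{hyperref}
\setlist{itemsep=2pt,topsep=3pt}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\MSF}{\mathrm{MSF}}
\newcommand{\nis}{\mathrm{nis}}
\newcommand{\E}{\mathbb{E}}
\newenvironment{algobox}{\begin{center}\begin{tabular}{|p{0.95\textwidth}|}\hline}{\\ \hline\end{tabular}\end{center}}

\title{Dynamic Weight Approximation for Minimum Spanning Forest\\ in Time Subpolynomial in $W/\eps$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
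\maketitle

\begin{abstract}
We study deterministic fully dynamic algorithms that keep a $(1+\eps)$-approximation of the weight of a minimum spanning forest of an $n$-vertex graph with edge weights in $[1,W]$. The best known update time that does not depend on $n$ is $O(W^2\log W/\eps^3)$, due to Henzinger and Peng. Let $\kappa=\min\{n,W/\eps\}$.

(1) We give an algorithm with \emph{worst-case} update time $2^{O(\sqrt{\log\kappa})}$.

(2) We give an algorithm with \emph{amortized} update time $O(\log^4\kappa)$.

(3) We prove that every deterministic algorithm needs $\Omega(\log\kappa)$ amortized time per operation, in the cell-probe model with cells of $O(\log n)$ bits.

Thus the deterministic amortized complexity of the problem is $\log^{\Theta(1)}\kappa$, and deterministic constant time is possible exactly when $W/\eps$ is bounded. We do not obtain a polylogarithmic bound in the worst case. Such a bound would settle the corresponding open problem for dynamic connectivity.
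\end{abstract}

\section{Introduction}

A minimum spanning forest (MSF) of an edge-weighted graph $G$ consists of a spanning tree of least weight in each connected component. This paper is about tracking its weight $M$ while $G$ changes. A \emph{fully dynamic} algorithm receives a sequence of updates $\mathbf{Insert}(u,v,w)$ and $\mathbf{Delete}(u,v)$. After each of them it must be able to report a \emph{$(1+\eps)$-approximation} of $M$, that is, a number $\overline M$ with $(1-\eps)M\le \overline M\le(1+\eps)M$. Throughout, $G$ is a simple graph on $n$ vertices, its weights lie in $[1,W]$, and $0<\eps\le 1/2$.

One way to solve the problem is to maintain the forest itself. This can be done deterministically in $O(\log^4 n)$ amortized time per update \cite{HLT01}, with a slight improvement in \cite{HRW15}, and in $n^{o(1)}$ worst-case time \cite{NSW17,CGL20}. Meierhans, Probst Gutenberg and Yeh \cite{MPY26} recently obtained polylogarithmic worst-case time with a randomized algorithm. Some dependence on $n$ is unavoidable here, since even the exact value of $M$ costs $\Omega(\log n)$ time per operation \cite{PD06}.

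Henzinger and Peng \cite{HP20} showed that for an approximate value the dependence on $n$ disappears. Their deterministic algorithm has worst-case update time $O(W^2\log W/\eps^3)$. They also gave a randomized algorithm for graphs that always have many edges, and they proved that deterministic algorithms need superconstant time when $W\ge(\log n)^{\omega(1)}$. Table~\ref{tab:known} collects these bounds. The deterministic upper bound is polynomial in $W/\eps$, while the lower bounds are at most logarithmic and say nothing when $W/\eps$ is polylogarithmic in $n$. This leaves the question: \emph{how does the update time really depend on $W$ and $\eps$?}

\begin{table}[ht]
\centering
\begin{tabular}{l|l}
\hline
deterministic, worst-case & $O(W^2\log W/\eps^3)$ \cite{HP20};\quad $n^{o(1)}$ \cite{CGL20}\\
deterministic, amortized & $O(\log^4 n)$ \cite{HLT01,HRW15};\quad $O\big(\frac{\log W\log^2 n}{\eps\log\log n}\big)$ \cite{HK99,WN13}\\
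randomized, worst-case & $\log^{O(1)}n$ \cite{MPY26};\quad $O(\log W/\eps^4)$ if $W=O\big(\frac{(m^*)^{1/6}}{\log^{2/3}n}\big)$ \cite{HP20}\\
lower bounds & $\omega(1)$ if $W\ge(\log n)^{\omega(1)}$;\quad $\Omega(\log n)$ if $W=n^{\Omega(1)}$ \cite{HP20}\\
\hline
\end{tabular}
\caption{Earlier bounds. Here $m^*$ is the least number of edges that the graph ever has.}
\label{tab:known}
\end{table}

\begin{table}[ht]
\centering
\begin{tabular}{l|ll}
\hline
deterministic, worst-case & $2^{O(\sqrt{\log\kappa})}$ & Theorem~\ref{thm:wc}\\
deterministic, amortized & $O(\log^4\kappa)$ & Theorem~\ref{thm:am}\\
deterministic lower bound & $\Omega(\log\kappa)$ & Theorem~\ref{thm:lb}\\
\hline
\end{tabular}
\caption{The bounds of this paper, where $\kappa=\min\{n,W/\eps\}$.}
\label{tab:ours}
\end{table}

We show that the parameter
\[
\kappa=\min\{n,\,W/\eps\}
\]
plays the role that $n$ plays for the exact problem; see Table~\ref{tab:ours}. Our main result replaces the polynomial bound of \cite{HP20} by a subpolynomial one.

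\begin{restatable}{theorem}{thmwc}\label{thm:wc}
There is a deterministic fully dynamic algorithm that maintains a $(1+\eps)$-approximation of the weight of an MSF with worst-case update time $2^{O(\sqrt{\log\kappa})}$ and constant query time.
\end{restatable}

With amortization the time becomes polylogarithmic.

\begin{restatable}{theorem}{thmam}\label{thm:am}
There is a deterministic fully dynamic algorithm that maintains a $(1+\eps)$-approximation of the weight of an MSF with amortized update time $O(\log^4\kappa)$ and constant query time.
\end{restatable}

Theorem~\ref{thm:am} is optimal up to the exponent, for every choice of the parameters.

\begin{restatable}{theorem}{thmlb}\label{thm:lb}
Let $W/\eps\ge64$ and let $n$ be sufficiently large. For every deterministic data structure with cells of $O(\log n)$ bits that maintains a $(1+\eps)$-approximation of the weight of an MSF, there is a sequence of $O(n)$ operations, starting from the empty graph, on which it makes $\Omega(n\log\kappa)$ cell probes.
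\end{restatable}

In particular, deterministic constant time is possible if and only if $W/\eps=O(1)$. Theorem~\ref{thm:lb} also separates deterministic from Monte Carlo algorithms. For $W=1$ and $\eps=n^{-1/4}$ it gives $\Omega(\log n)$ time per operation, and its proof queries only graphs with $M=\Theta(n)$. On such graphs the randomized algorithm of \cite[Appendix~A]{HP20} takes constant time.

For $\kappa=n$ our worst-case algorithm makes no error, which gives the following explicit form of the known $n^{o(1)}$ bound. Its proof does not use expander decompositions.

\begin{corollary}\label{cor:exact}
An exact MSF can be maintained deterministically with worst-case update time $2^{O(\sqrt{\log n})}$.
\end{corollary}

The statement one would most like is a deterministic \emph{worst-case} bound of $\log^{O(1)}\kappa$, and we do not prove it. For $W=1$ and $\eps=1/(2n)$ the estimate determines the number of connected components. Such a bound would therefore give deterministic dynamic connectivity in polylogarithmic worst-case time, which is a major open problem \cite{MP25,MPY26}.

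\subsection{Our techniques}

The algorithm of \cite{HP20} treats each of $O(\log W/\eps)$ weight thresholds separately, and it explores up to $\Theta(W/\eps)$ vertices after every update. We can afford neither. Instead we maintain one forest that contains all but a $1/\mathrm{poly}(W/\eps)$ fraction of the edges of the MSF.

\medskip\noindent\textbf{Filters.}
Our basic tool is a deletions-only data structure that we call a \emph{filter}. It puts all edges outside a forest to sleep, and it wakes up a few of them after each deletion. It may make mistakes: up to a $1/K$ fraction of the edges may be asleep although they belong to the MSF. We turn filters into a fully dynamic algorithm by adapting the reduction of Henzinger and King \cite{HK97} and Holm, de Lichtenberg and Thorup \cite{HLT01}, which was deamortized in \cite{WN17,NSW17}. A woken edge is treated like a new insertion, as in \cite{MP25,MPY26}. Since errors are allowed, we can process updates in large batches and cut the forest into trees with at most $K$ vertices. This replaces every factor $\log n$ in the reduction by $\log K$.

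\medskip\noindent\textbf{The worst-case filter.}
The heaviest edge of a cycle can sleep until another edge of that cycle is deleted. So it would suffice to find many edge-disjoint cycles. One can do this by repeatedly joining two edges $uy$ and $uy'$ into a virtual edge $yy'$ whenever $y$ and $y'$ lie in the same part of an ever finer partition. Virtual edges of this kind are familiar from work on short cycle decompositions, in particular that of Parter and Yogev \cite{PY19}. However, a graph may have girth $\Omega(\log n)$, and then no cycles appear within a number of rounds that depends only on $K$.

The main new idea is that we may stop after $O(\sqrt{\log K})$ rounds anyway. We choose the partitions so that the neighbors of each vertex are spread over many parts, and in each round we reserve the lightest edges at every vertex. A counting argument then shows that both ends of a surviving virtual edge are connected to $K$ vertices by lighter edges. Few edges of the MSF have this property. The argument remains valid under deletions if we give up a constant number of virtual edges whenever a reserved edge is lost.

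\medskip\noindent\textbf{The amortized filter.}
Here we truncate the decremental algorithm of \cite{HLT01}. A tree with at least $2K$ vertices never looks for a replacement edge, so $O(\log K)$ levels suffice.

\medskip\noindent\textbf{The lower bound.}
The lower bounds of \cite{HP20} place a hard instance with about $W/\eps$ vertices inside a large graph, and they become weak when a cell has many more than $\log(W/\eps)$ bits. We use all $n$ vertices, in a version of the permutation grid of P\u{a}tra\c{s}cu and Demaine \cite{PD06} with many rows and few columns. An approximate weight can only verify a permutation approximately. We show that this is still enough for their information transfer argument.

\subsection{Other related work}

Estimating the weight of an MSF from the numbers of components at all weight thresholds goes back to Chazelle, Rubinfeld and Trevisan \cite{CRT05}. Randomized dynamic connectivity with polylogarithmic worst-case time was obtained by Kapron, King and Mountjoy \cite{KKM13}, and against an adaptive adversary by Meierhans and Probst Gutenberg \cite{MP25}. The latter paper also reduces deterministic worst-case connectivity to computing sparsifiers with low-congestion embeddings, and the use of cycles in our filter is in the same spirit. Short cycle decompositions were introduced by Chu et al.~\cite{CGP18} and improved in \cite{LSY19,PY19}.

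\section{Preliminaries}\label{sec:prelim}

We work on a word RAM with words of $O(\log n)$ bits and constant-time arithmetic on weights. The graph is initially empty; any other initial graph can be inserted edge by edge. A deletion comes with a pointer to the edge, which an adjacency matrix can supply. We use the standard device that makes array initialization take constant time. Logarithms are binary. We write $\nis(G)$ for the number of non-isolated vertices of $G$, so that $\nis(G)\le2M$.

We order the edges of a multigraph $H$ by weight and break ties by a fixed rule. The words \emph{lighter} and \emph{heavier} refer to this strict order, and $\MSF(H)$ is the edge set of the resulting unique MSF. Let $H_{<e}$ and $H_{\le e}$ be the subgraphs formed by the edges lighter than $e$, without and with $e$. We use three standard facts.
\begin{enumerate}[label=(M\arabic*)]
\item An edge $e$ lies outside $\MSF(H)$ if and only if it is the heaviest edge of some cycle. Hence an edge of $\MSF(H)$ belongs to the MSF of every subgraph that contains it.
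\item If $T\subseteq\MSF(H)$, then $\MSF(H/T)=\MSF(H)\setminus T$.
\item If the weights lie in $[0,W]$, one update changes the weight of the MSF by at most $W$.
\end{enumerate}

\begin{lemma}\label{lem:big}
Let $H$ have $N$ vertices. At most $N/s$ edges $e\in\MSF(H)$ have both endpoints in components of $H_{<e}$ with at least $s$ vertices.
\end{lemma}
\begin{proof}
Let $Y$ be the set of these edges. Let $U$ be a tree of $\MSF(H)\setminus Y$ that is incident with an edge of $Y$, and let $e$ be the lightest such edge. Consider the component of $H_{<e}$ containing the endpoint of $e$ in $U$. It is spanned by edges of $\MSF(H)$ lighter than $e$, and none of these leaves $U$. So $U$ has at least $s$ vertices. There are at most $N/s$ such trees, and $Y$ forms a forest on them.
\end{proof}

\begin{lemma}\label{lem:boruvka}
Let $H$ have $h$ edges and no isolated vertices, and let $S\ge2$. In time $O(h\log S)$ one can find a forest $T\subseteq\MSF(H)$ in which every tree has at least $S$ vertices or spans a component of $H$.
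\end{lemma}
\begin{proof}
Run $\lceil\log S\rceil$ rounds of Bor\r{u}vka's algorithm, in each of which every tree picks the lightest edge leaving it. After $i$ rounds, a tree that does not span a component has at least $2^i$ vertices.
\end{proof}

\begin{definition}\label{def:filter}
A \emph{$K$-filter} with \emph{recourse} $\rho\ge1$ is a deterministic data structure that is initialized with a loopless multigraph $H$ with $h$ edges, maximum degree at most $3$ and no isolated vertices, and then receives edge deletions. At initialization it declares each edge \emph{awake} or \emph{asleep}. Later it may wake up sleeping edges, and it reports them. We require:
\begin{enumerate}[label=(F\arabic*)]
\item the edges that are initially awake belong to the MSF of the initial graph;
\item at all times, at most $h/K$ sleeping edges belong to the MSF of the current graph;
\item each deletion wakes up at most $\rho$ edges.
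\end{enumerate}
The filter has \emph{worst-case cost} $\tau$ if initialization takes time $O(h\tau)$ and each deletion takes time $O(\tau)$. It has \emph{amortized cost} $\tau$ if initialization and all deletions together take time $O(h\tau)$.
\end{definition}

\section{An Algorithm with Worst-Case Update Time}\label{sec:wc}

We derive Theorem~\ref{thm:wc} from two results whose proofs are deferred to Sections~\ref{sec:reduction} and~\ref{sec:wcfilter}. The first turns filters into a fully dynamic algorithm for graphs of bounded degree.

\begin{theorem}\label{thm:reduction}
Let $m\ge1$ and $k\ge2$ be integers and let $K=16k^2$. Suppose there is a $K$-filter with recourse $\rho$ and worst-case (respectively, amortized) cost $\tau$. Consider at most $m$ updates to an initially empty graph with maximum degree at most $3$ and weights in $[0,W]$. There is a deterministic algorithm that maintains the weight of the MSF up to an additive error $3Wm/k$, with worst-case (respectively, amortized) update time $O(\rho(\tau+\log k)\log^2k)$. If $k>m$, it maintains the MSF exactly.
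\end{theorem}

\begin{theorem}\label{thm:wcfilter}
For every $K\ge2$ there is a $K$-filter with recourse and worst-case cost $2^{O(\sqrt{\log K})}$.
\end{theorem}

The following algorithm reduces the general problem to Theorem~\ref{thm:reduction}. It is stated for $W/\eps\le n$, and $c$ is a sufficiently large constant. Step~3 is the usual degree reduction \cite{Fre85}.

\begin{algobox}
\textsc{EstimateWeight}$(G,\eps,W)$ \quad $\triangleright$ \textbf{Maintaining the estimate $\overline M$}
\begin{enumerate}
\item Let $q=\lceil16W/\eps\rceil$ and $k=cq^2$. Round each weight down to a multiple of $\eps/4$.
\item Every vertex \emph{selects} $q$ incident edges of least weight, or all of them if it has fewer. Let $G'$ consist of the edges selected by at least one endpoint.
\item Obtain $G''$ from $G'$ by replacing each vertex of degree $d$ by a path of $d$ vertices, one for each incident edge. The path edges have weight $0$.
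\item Divide the updates of $G''$ into epochs. An epoch that starts when $G''$ has $\mu$ edges lasts for $\lfloor\mu/4\rfloor+1$ updates. During this epoch, feed $G''$ to a new instance of Theorem~\ref{thm:reduction} with parameters $m=2\mu+3$ and $k$. This instance supplies $\overline M$ from the end of the epoch until the end of the next one. If $G$ has no edges, $\overline M=0$.
\end{enumerate}
\end{algobox}

\thmwc*
\begin{proof}
Assume first that $W/\eps\le n$. In Step~4, each update copies four more edges of $G''$ to the new instance, and updates that concern copied or new edges are passed on. The instance is then up to date at the end of the epoch. Over its two epochs it receives at most $2\mu+3$ updates, and $G''$ has at least $9\mu/16-2$ edges throughout. So the instance in use always satisfies $m=O(|E(G'')|+1)$.

\medskip\noindent\textbf{Correctness.}
Let $\nu=\nis(G)\ge1$. Rounding changes the weight of the MSF by at most $\eps M/4$, because the MSF has at most $M$ edges. From now on weights are rounded. Let $r(H)$ be the number of edges in a spanning forest of $H$, and let $H^{(t)}$ consist of the edges of weight at most $t$. By Kruskal's algorithm, the weight of $\MSF(H)$ is
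\[
\int_0^W\big(r(H)-r(H^{(t)})\big)\,dt .
\]
A component of $G'^{(t)}$ that is not a component of $G^{(t)}$ contains an endpoint of an unselected edge of weight at most $t$. It then also contains the $q$ selected neighbors of that endpoint. There are at most $\nu/q$ such components, so $0\le r(G^{(t)})-r(G'^{(t)})\le\nu/q$ for all $t$. Hence Step~2 changes the weight of the MSF by at most $W\nu/q$.

Step~3 does not change this weight, and $G''$ has at most $3q\nu$ edges. Therefore $m=O(q\nu)$, and the error $3Wm/k$ of Step~4 is at most $W\nu/q$ if $c$ is large enough. As $\nu\le2M$, the total error is at most $\eps M/4+4WM/q\le\eps M/2$.

\medskip\noindent\textbf{Running time.}
There are $O(q)$ distinct rounded weights. Each vertex stores its selected and its unselected edges in two balanced search trees that have one node, holding a list of edges, for each weight that occurs. An update of $G$ takes $O(\log q)$ time in these trees. It causes $O(1)$ updates of $G'$, of $G''$, and of the two live instances. By Theorems~\ref{thm:reduction} and~\ref{thm:wcfilter}, each of them takes time $2^{O(\sqrt{\log k})}=2^{O(\sqrt{\log\kappa})}$.

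\medskip
If $W/\eps>n$, we skip Steps~1 and~2 and take $k=cn^2$. Then $k>m$ for every instance, so the MSF of $G''$, and with it an MSF of $G$, is maintained exactly in time $2^{O(\sqrt{\log n})}$. This also proves Corollary~\ref{cor:exact}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:reduction}}\label{sec:reduction}

\subsubsection{Compressing a forest}

We use the top trees of Alstrup, Holm, de Lichtenberg and Thorup \cite{AHLT05}. They represent each tree with $s\ge2$ vertices of a dynamic forest by a binary tree of height $O(\log s)$. Its nodes are \emph{clusters}: subtrees with at most two \emph{boundary} vertices, through which they meet the rest of the tree. The leaves are the edges, and an inner node is the edge-disjoint union of its children. A cluster with two boundary vertices stores the heaviest edge on the path between them. Links, cuts, and queries for the size or a centroid (median) of a tree take $O(\log s)$ worst-case time, where $s$ is the size of the trees involved.

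Let $F$ be a forest and let $A$ be a set of further edges such that $F\cup A$ has maximum degree at most $3$. Call the endpoints of $A$ \emph{terminals}, and let $F^*$ be the union of all paths in $F$ between terminals. Splitting $F^*$ at the terminals and at its vertices of degree $3$ gives at most $4|A|$ paths. The \emph{kernel} of $(F,A)$ is the multigraph that has the edges of $A$ and one edge for each of these paths. We view an edge of $A$ as a path of length one. The \emph{representative} of a kernel edge is the heaviest edge on its path, and kernel edges are ordered by their representatives.

The kernel is loopless, has maximum degree at most $3$, and has at most $5|A|$ edges. Its cycles correspond to the cycles of $F\cup A$, and the heaviest edge of a kernel cycle is represented by the heaviest edge of the corresponding cycle.

\begin{lemma}\label{lem:kernel}
Suppose $F$ is stored in top trees and its trees have at most $K$ vertices. The kernel of $(F,A)$ can be computed in time $O(|A|\log K)$. Moreover, the kernel edges can be given disjoint \emph{regions}, each a set of edges containing the path of its kernel edge. As long as $F$ is not modified, the region containing a given edge, if there is one, can be found in time $O(\log K)$.
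\end{lemma}
\begin{proof}
Mark every edge of $F$ that is incident with a terminal, and all its ancestors in the top tree. The marked leaves and the unmarked children of marked nodes partition the edges of the trees that contain terminals into $O(|A|\log K)$ clusters. An unmarked cluster contains no terminal. So a path between terminals either avoids its edges or crosses it from one boundary vertex to the other.

Keep the marked leaves, replace each unmarked cluster of the partition that has two boundary vertices by a single edge, and drop the others. In the resulting forest, repeatedly remove non-terminal leaves, and suppress non-terminal vertices of degree $2$. This yields the kernel. The region of a kernel edge is the union of the clusters merged into it, or the edge itself if it is in $A$. To locate an edge of $F$, climb to its cluster in the partition.
\end{proof}

\subsubsection{The dynamic algorithm}

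Let $b=\max\{1,\lfloor m/k\rfloor\}$, so that $m/k\le2b$. We divide the updates into at most $2k$ \emph{batches} of $b$ updates. Let $G_t$ be the graph after batch $t$. An edge that is deleted and inserted again counts as a new edge. The work for batch $t$ is called \emph{tick} $t$. It is spread over the last update of batch $t$ and the next $b-1$ updates.

At the end of tick $t$, every edge of $G_t$ is in exactly one of three states.
\begin{itemize}
\item It belongs to a forest $F$, stored in top trees, whose trees have at most $K$ vertices. We write $F_t$ for this forest.
\item It belongs to a set $C$ of \emph{connectors}.
\item It carries a \emph{stamp}, which is the number of the tick in which it was last set aside.
\end{itemize}
The estimate is the weight of $F_t$ for the last completed tick $t$. During a tick there is also a \emph{pool} $P$ of edges that await a decision. We keep a log of the deletions, of the stamps, and of the links and cuts in $F$.

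A \emph{block} of level $j\ge0$ is an interval $I$ of $2^j$ consecutive ticks whose last tick $t_I$ is a multiple of $2^j$. Its \emph{parent} is the block of level $j+1$ containing it. Each block $I$ has a $K$-filter $\Phi_I$ that runs on a kernel and has a private, frozen copy of the forest from which that kernel was computed. The filter \emph{processes} a batch by deleting every kernel edge whose region contains an edge deleted in the batch. It follows one rule:
\begin{quote}
Whenever a kernel edge of $\Phi_I$ is declared awake at initialization, is woken up, or is deleted, and its representative carries a stamp in $I$, the representative is \emph{released}: it loses its stamp and joins $P$.
\end{quote}

The filter of the block $\{t\}$ is built in tick $t$ and is \emph{current} at once. The filter of a block $I$ of level $j\ge1$ is built in the background, as follows.
\begin{itemize}
\item During the $2^{j-1}$ ticks after $t_I$, we bring its copy of the forest to the state $F_{t_I}$. We scan the edges that were stamped during $I$ and let $A_I$ be the set of those that still carry a stamp in $I$. We then initialize $\Phi_I$ on the kernel of $(F_{t_I},A_I)$.
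\item During the next $2^{j-1}$ ticks, $\Phi_I$ processes the batches $t_I+1,\dots,t_I+2^j$, two per tick. It becomes current in tick $t_I+2^j$.
\end{itemize}
A current filter processes one batch per tick. It is discarded when the filter of its parent becomes current, which happens by tick $t_I+3\cdot2^j$. So at most four filters of each level exist at any time. We keep four copies of the forest for each level, use them in turn, and update a copy by replaying the log.

\begin{algobox}
\textsc{Tick}$(t)$ \quad $\triangleright$ \textbf{Processing batch $t$}
\begin{enumerate}
\item Remove the deleted edges from $F$, from $C$, and from the stamped edges. Let $P$ consist of the remaining connectors and the new edges of $G_t$. Set $C=\emptyset$.
\item Advance all filters as described above. This may release edges into $P$.
\item Initialize $\Phi_{\{t\}}$ on the kernel of $(F,P)$. Remove the representative of each sleeping kernel edge from $F\cup P$ and give it the stamp $t$.
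\item Link the remaining edges of $P$ into $F$, one at a time. Whenever a tree has more than $K$ vertices, cut the edge from a centroid to its largest branch and put this edge into $C$.
\end{enumerate}
\end{algobox}

\subsubsection{Putting it together}

\noindent\textbf{Correctness.}
By (F1), every cycle of the kernel in Step~3 has a sleeping edge. So $F\cup P$ is a forest after Step~3, and the links in Step~4 are legal.

\begin{claim}\label{cl:error}
For every $t$, we have $|\MSF(G_t)\setminus F_t|\le m/k$. Also $|C|\le m/k$ at the end of tick $t$.
\end{claim}
\begin{proof}
Degrees are at most $3$, so a cut in Step~4 leaves two trees with at least $K/3$ vertices each. At the end of the step, every endpoint of a connector therefore lies in a tree with at least $K/3$ vertices. There are at most $6m/K$ such trees and $F\cup C$ is a forest. Hence $|C|\le6m/K$.

Now let $e$ carry a stamp at the end of tick $t$. A filter is discarded only when that of its parent becomes current, so the stamp lies in a block $I$ whose filter is current. Stamps in $I$ are not issued after tick $t_I$, so $e$ has carried its stamp ever since that tick. Thus $e$ represents a kernel edge of $\Phi_I$: by Step~3 if $I$ has level $0$, and because $e\in A_I$ otherwise. Since $e$ has not been released, this kernel edge is asleep and has not been deleted.

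The paths of all undeleted kernel edges of $\Phi_I$ lie in $G_t$. By (M1), if $e\in\MSF(G_t)$, then its kernel edge is in the MSF of the current graph of $\Phi_I$. A kernel has at most $m$ edges, so by (F2) this happens for at most $m/K$ edges per filter. There are at most $\log k+2\le2k$ levels, and hence at most $8k$ filters. In total, $|\MSF(G_t)\setminus F_t|\le(8k+6)m/K\le m/k$.
\end{proof}

Since $F_t$ is a forest in $G_t$, we have $|F_t\setminus\MSF(G_t)|\le|\MSF(G_t)\setminus F_t|$. So the weights of $F_t$ and $\MSF(G_t)$ differ by at most $Wm/k$. The last completed tick is at most $2(b-1)\le2m/k$ updates old. By (M3), the error of the estimate is at most $3Wm/k$. If $k>m$, then $b=1$, there is no delay, and Claim~\ref{cl:error} gives $F_t=\MSF(G_t)$.

\medskip\noindent\textbf{Running time.}
We first bound the size of the pool. In one tick a filter processes at most $2b$ deletions, and each of them releases at most $\rho+1$ edges.

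A filter of level $j\ge1$ also releases edges at initialization. By (F1) and the correspondence of cycles, these edges lie in $A_I\cap\MSF(F_{t_I}\cup A_I)$. The forest $\MSF(F_{t_I}\cup A_I)$ has at most $|\MSF(G_{t_I})|$ edges, and by (M1) it contains $F_{t_I}\cap\MSF(G_{t_I})$, which is disjoint from $A_I$. So by Claim~\ref{cl:error} at most $m/k\le2b$ edges are released in this way.

There are $O(\log k)$ filters, at most $2b$ connectors, and at most $b$ new edges. Hence the pool has at most $p=O(b\rho\log k)$ edges in each tick. A tick then issues at most $5p$ stamps. It performs $O(p)$ links and cuts, since each link in Step~4 is followed by $O(1)$ cuts. All trees involved have at most $2K$ vertices.

For a block $I$ of level $j$, updating the copy of the forest replays $O(2^jp)$ operations, and the kernel has $O(2^jp)$ edges. By Lemma~\ref{lem:kernel}, building $\Phi_I$ takes time $O(2^jp(\tau+\log K))$, which is $O(p(\tau+\log K))$ per tick. If $\tau$ is a worst-case cost, processing batches adds $O(b(\tau+\log K))$ per filter and tick. If $\tau$ is an amortized cost, all deletions in $\Phi_I$ take time $O(2^jp\tau)$, which we charge to the ticks of $I$.

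Summing over the levels, a tick costs $O(p(\tau+\log k)\log k)$. Dividing by $b$ gives the bound of Theorem~\ref{thm:reduction}. \qed

\subsection{Proof of Theorem~\ref{thm:wcfilter}}\label{sec:wcfilter}

Let
\[
L=\lceil\sqrt{\log K}\,\rceil,\qquad \Lambda=8^{L+2},\qquad \Delta=\Lambda^7 .
\]
Then $\Lambda^L\ge K$, while $\Lambda$, $\Delta$ and $\log K$ are all $2^{O(L)}$.

\subsubsection{Putting edges to sleep in a dense graph}

\begin{lemma}\label{lem:dense}
Let $B$ be a loopless multigraph with $N$ vertices, maximum degree at most $\Delta$, and at least $N\Delta/32$ edges. In time $N\cdot2^{O(L)}$ one can find a set $Y$ of at least $|E(B)|/\Lambda$ edges and a data structure with the following properties.
\begin{enumerate}[label=(\alph*)]
\item It handles an edge deletion in time $2^{O(L)}$ by removing at most $16^L$ edges from $Y$. These include the deleted edge if it is in $Y$.
\item At all times, at most $N/K$ edges of $Y$ belong to the MSF of the current graph.
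\end{enumerate}
\end{lemma}

\begin{proof}
We build loopless multigraphs $B_0=B,B_1,\dots$ on the vertex set of $B$, going no further than $B_L$. Every edge of $B_i$ stands for a trail in $B$ between its endpoints, and the trails of distinct edges of $B_i$ are edge-disjoint. We compare such edges by the heaviest edges of their trails.

\begin{algobox}
\textsc{Pair}$(B_i)$ \quad $\triangleright$ \textbf{Building $B_{i+1}$}
\begin{enumerate}
\item Split each class of parallel edges into pairs, with at most one edge left over. If there are at least $|E(B_i)|/4$ pairs, stop the construction. Otherwise keep only the left-over edges. They form a simple graph.
\item A \emph{collision} is a vertex together with two of its neighbors that have the same color. Color the vertices one at a time with $\Lambda^5$ colors, each time creating as few new collisions as possible. Call this coloring $\chi_i$. For every vertex $u$ and every color shared by more than $\Lambda^4$ of its neighbors, remove the edges from $u$ to these neighbors. Let $B_i'$ be the remaining graph, and let $d_i(y)$ be the degree of $y$ in it.
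\item The \emph{supports} of a vertex $y$ are its $\lceil d_i(y)/8\rceil+\Lambda^5$ lightest edges in $B_i'$, or all of them if it has fewer. An edge of $B_i'$ is \emph{free} if it is a support of neither endpoint.
\item Orient the free edges arbitrarily. Group them by their tail and the color of their head, and split each group into pairs, with at most one edge left over. For each pair $uy,uy'$, put an edge $yy'$ into $B_{i+1}$. Its trail is the concatenation of the two trails.
\end{enumerate}
\end{algobox}

Since $B_i'$ is simple, $B_{i+1}$ has no loops. The degree of $y$ in $B_{i+1}$ is at most $d_i(y)\le\Delta$. By induction, the two endpoints of an edge of $B_i$ agree in the colorings $\chi_0,\dots,\chi_{i-1}$. Each call takes time $O(N\Delta^2)$.

If the construction stops in Step~1, we let $Y$ contain, for each pair of parallel edges, the heaviest edge on its two trails. Otherwise we let $Y$ contain the heaviest edge on the trail of each edge of $B_L$.

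\medskip\noindent\textbf{The size of $Y$.}
Let $e_i=|E(B_i)|$. We show by induction that $e_i\ge e_0/8^i$. If this holds for some $i<L$, then $e_i\ge N\Delta/(32\cdot8^L)\ge N\Lambda^6$. Suppose the construction does not stop. Then Step~1 keeps at least $e_i/2$ edges.

There are at most $N\Delta^2/2$ triples consisting of a vertex and two of its neighbors. When a vertex is colored, at most a $\Lambda^{-5}$ fraction of the triples in which it is the later neighbor become collisions. So there are at most $N\Lambda^9/2$ collisions. A group of $s>\Lambda^4$ equally colored neighbors of a vertex accounts for $\binom s2\ge s\Lambda^4/2$ collisions. Hence Step~2 removes at most $N\Lambda^5$ edges.

At most $|E(B_i')|/4+N(\Lambda^5+1)$ edges are supports, and at most $N\Lambda^5$ free edges are left over in Step~4. Therefore
\[
2e_{i+1}\ \ge\ \tfrac34\big(\tfrac12e_i-N\Lambda^5\big)-N(\Lambda^5+1)-N\Lambda^5\ \ge\ \tfrac38e_i-3N\Lambda^5\ \ge\ \tfrac14e_i ,
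\]
which completes the induction. In both cases of the definition, $|Y|\ge e_0/(4\cdot8^L)\ge e_0/\Lambda$.

\medskip\noindent\textbf{Handling deletions.}
The graphs $B_i$, the numbers $d_i(y)$ and the supports are never recomputed. Instead, edges \emph{die}. An edge of $B_0$ dies when it is deleted. When an edge $f$ of $B_i$ dies and $B_{i+1}$ exists, we do the following.
\begin{itemize}
\item If $f$ was paired in Step~4, the resulting edge of $B_{i+1}$ dies.
\item For each endpoint $y$ of which $f$ is a support, eight of the living edges of $B_{i+1}$ at $y$ die, or all of them if there are fewer.
\end{itemize}
An edge leaves $Y$ as soon as the edge of $B_L$, or one of the two parallel edges, from which it was chosen dies.

The trail of a living edge contains no deleted edge. One death in $B_i$ causes at most $16$ deaths in $B_{i+1}$. If we keep a list of the living edges at each vertex of each $B_i$, property (a) follows.

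The second rule has the following consequence.
\begin{itemize}
\item[$(*)$] If $y$ is an endpoint of a living edge $f$ of $B_{i+1}$, then $y$ has at least $\Lambda^5$ living supports in $B_i'$, and all of them are lighter than $f$.
\end{itemize}
Indeed, $f$ was formed from a free edge at $y$. So $y$ has exactly $\lceil d_i(y)/8\rceil+\Lambda^5$ supports, all lighter than that free edge and hence lighter than $f$. If $\lceil d_i(y)/8\rceil$ of them had died, then all of the at most $d_i(y)$ edges of $B_{i+1}$ at $y$ would be dead.

\medskip\noindent\textbf{Correctness.}
From now on $B$ denotes the current graph. Suppose the construction stopped in Step~1. Then every edge of $Y$ is the heaviest edge of a closed trail in $B$, and hence of a cycle. So no edge of $Y$ is in $\MSF(B)$.

Otherwise, let $e\in Y$ be the heaviest edge on the trail of a living edge $f$ of $B_L$, and let $y$ be an endpoint of $f$. Put $S_L=\{y\}$. For $i=L-1,\dots,0$, let $S_i$ be the set of vertices $u$ such that $uz$ is a living support in $B_i'$ of some $z\in S_{i+1}$. By $(*)$ and downward induction on $i$, every vertex of $S_i$
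\begin{itemize}
\item is an endpoint of a living edge of $B_i$ that is not heavier than $f$,
\item is connected to $y$ in $B_{<e}$, and
\item agrees with $y$ in the colorings $\chi_0,\dots,\chi_{i-1}$.
\end{itemize}
Each vertex of $S_{i+1}$ has at least $\Lambda^5$ living supports in $B_i'$, and they lead to $S_i$. On the other hand, all vertices of $S_{i+1}$ have the same color under $\chi_i$. By Step~2, a vertex of $S_i$ is therefore adjacent in the simple graph $B_i'$ to at most $\Lambda^4$ of them. It follows that $|S_i|\ge\Lambda|S_{i+1}|$, and so $|S_0|\ge\Lambda^L\ge K$.

Thus both endpoints of $f$ lie in components of $B_{<e}$ with at least $K$ vertices. The trail of $f$ joins each endpoint of $e$ to an endpoint of $f$ within $B_{<e}$, so the same is true for the endpoints of $e$. Lemma~\ref{lem:big} now gives (b).
\end{proof}

\subsubsection{The filter}

Let $H$ be the input, with $h$ edges, and let $D=\Delta/4$. We compute the forest $T$ of Lemma~\ref{lem:boruvka} with $S=2DK$. The edges of $T$ are declared awake and all other edges asleep, so (F1) holds.

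To decide when sleeping edges wake up, we assign them to \emph{rounds}. Let $X$ be the set of sleeping edges not yet assigned, and let $x=|X|$. While $x\ge h/(2K)$, we perform a round as follows.

The \emph{load} of a vertex is the number of edges of $X$ at it. We partition every tree of $T$ into subtrees, called \emph{pieces}, so that each piece has load at most $3D$, and at least $D$ unless it is a whole tree. To do so, root the tree at a leaf, so that every vertex has at most two children. Going upwards, cut off the current subtree as soon as its load reaches $D$; at that moment the load is at most $2D+1$. If a part of load less than $D$ remains at the root, merge it with an adjacent piece if there is one.

If at least $x/2$ edges of $X$ have both endpoints in the same piece, let $Y$ be the set of these edges. Otherwise, let $B$ be the multigraph on the pieces formed by the edges of $X$ that join different pieces, without its isolated vertices. At most $2x/D$ pieces have load at least $D$. Any other vertex of $B$ is a whole tree of $T$ that does not span a component, and there are at most $2h/S\le2x/D$ of those. So $B$ has $N\le4x/D=16x/\Delta$ vertices, maximum degree at most $\Delta$, and at least $x/2\ge N\Delta/32$ edges. We let $Y$ be the set given by Lemma~\ref{lem:dense}.

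In both cases, we assign the edges of $Y$ to the round and remove them from $X$. Since $|Y|\ge x/(2\Lambda)$, there are $O(\Lambda\log K)$ rounds. The fewer than $h/(2K)$ edges that remain unassigned are never woken up.

\medskip\noindent\textbf{Handling deletions.}
When an edge $e$ of $H$ is deleted, each round does the following. It \emph{withdraws} $e$ if $e$ was in $X$ at the start of the round. If $e$ is the first edge to be deleted from one of its pieces, it withdraws the at most $\Delta$ edges of that set $X$ incident with the piece. To withdraw an edge means to remove it from $Y$ in the first case above, and to delete it from $B$, if present, in the second case. Every undeleted edge that leaves a set $Y$ is woken up.

\medskip\noindent\textbf{Correctness.}
Fix a round, let $H$ be the current graph, and let $T'$ be the union of the pieces that have not lost an edge. By (M1), $T'\subseteq\MSF(H)$. In the first case, every edge of $Y$ closes a cycle with $T'$, so it is not in $\MSF(H)$. In the second case, the current edges of $B$ form a subgraph of $H/T'$. By (M2) and (M1), an edge of $Y\cap\MSF(H)$ lies in $\MSF(B)$. By Lemma~\ref{lem:dense}, the number of such edges is at most
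\[
\frac NK\le\frac{16x}{\Delta K}\le\frac1{2K}\cdot\frac{x}{2\Lambda},
\]
which is at most $1/(2K)$ times the number of edges assigned to the round. All rounds together thus contribute at most $h/(2K)$ sleeping edges of $\MSF(H)$, and the unassigned edges contribute at most $h/(2K)$ more. This proves (F2).

\medskip\noindent\textbf{Running time.}
There are $2^{O(L)}$ rounds, and each is built in time $h\cdot2^{O(L)}$. A deletion withdraws at most $\Delta$ edges per round. Each withdrawal takes time $2^{O(L)}$ and wakes up at most $16^L$ edges. So the recourse and the worst-case cost are $2^{O(L)}$. \qed

\section{An Algorithm with Amortized Update Time}\label{sec:am}

For the amortized bound we only need to change the filter.

\begin{theorem}\label{thm:amfilter}
For every $K\ge2$ there is a $K$-filter with recourse $2$ and amortized cost $O(\log^2K)$.
\end{theorem}

\thmam*
\begin{proof}
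Run \textsc{EstimateWeight} with the filter of Theorem~\ref{thm:amfilter}. By Theorem~\ref{thm:reduction}, each instance spends $O(\log^4k)$ amortized time per update that it receives, and $\log k=O(\log\kappa)$. The rest of the proof of Theorem~\ref{thm:wc} is unchanged.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:amfilter}}

The filter is the decremental algorithm of \cite{HLT01}, restricted to small trees. Let $H$ be the current graph, let $S=2K$, and call a tree \emph{large} if it has at least $S$ vertices. The awake edges form a forest $T$, initialized by Lemma~\ref{lem:boruvka}. Every edge has a \emph{level}, initially $0$. Let $T_i$ be the forest formed by the edges of $T$ of level at least $i$. We keep four invariants, all of which hold initially.
\begin{enumerate}[label=(I\arabic*)]
\item $T\subseteq\MSF(H)$, and every tree of $T$ is large or spans a component of $H$.
\item For $i\ge1$, every tree of $T_i$ that has an edge has at most $S/2^{i-1}$ vertices.
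\item For $i\ge1$, the endpoints of a sleeping edge of level $i$ are connected in $T_i$.
\item If $f$ is a sleeping edge of level $i$, then all edges in the component of $H_{\le f}$ containing $f$ have level at least $i$.
\end{enumerate}
By (I1), the edges of $\MSF(H)\setminus T$ form a forest on the at most $2h/S=h/K$ large trees. So (I1) implies (F1) and (F2).

\begin{algobox}
\textsc{Search}$(U,i)$ \quad $\triangleright$ \textbf{$U$ is a tree of $T_i$}
\begin{enumerate}
\item Raise all edges of the tree $U$ that have level $i$ to level $i+1$.
\item Examine the sleeping edges of level $i$ incident with $U$, lightest first. If an edge has both endpoints in $U$, raise it to level $i+1$. Otherwise wake it up, add it to $T$, and stop with success.
\end{enumerate}
\textsc{Delete}$(e)$
\begin{enumerate}
\item Remove $e$. If $e$ was asleep, stop. Otherwise let $j$ be its level.
\item For $i=j,j-1,\dots,1$: let $U$ be the smaller of the two trees of $T_i$ that contain an endpoint of $e$, and call \textsc{Search}$(U,i)$. Stop if it succeeds.
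\item For each endpoint of $e$ in turn: if its tree $U$ in $T$ is not large, call \textsc{Search}$(U,0)$.
\end{enumerate}
\end{algobox}

\noindent\textbf{Correctness.}
A deletion wakes up at most two edges. Step~1 of \textsc{Search}$(U,i)$ makes $U$ a tree of $T_{i+1}$. For $i\ge1$ the tree $U$ has at most half the vertices of a former tree of $T_i$, and for $i=0$ it is not large. So (I2) is preserved.

Removing $e$ can violate (I3) only at levels $i\le j$, and only for edges between the two trees of $T_i$ that contain the endpoints of $e$. A failed search at level $i$ shows that there is no such edge of level $i$. A successful search at a level $i\ge1$ finds such an edge, and adding it reconnects the two trees in $T_i,\dots,T_0$. Edges raised in \textsc{Search}$(U,i)$ satisfy (I3) because $U$ has become a tree of $T_{i+1}$. Hence (I3) is restored. Moreover, when \textsc{Search}$(U,i)$ starts, (I3) holds at all levels above $i$, so no edge of level greater than $i$ leaves $U$.

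Now consider the moment at which \textsc{Search}$(U,i)$ examines an edge $f$, and let $Z$ be the component of $H_{\le f}$ containing $f$. By (I4), all edges of $Z$ have level at least $i$. We claim that every edge $g\ne f$ of $Z$ that is incident with $U$ has both endpoints in $U$ and now has level greater than $i$. If $g\in T$, this follows from Step~1. If $g$ is asleep and had level greater than $i$ at the start of the search, it follows from the previous paragraph. Otherwise $g$ is lighter than $f$, so it has already been examined and raised.

If $f$ has both endpoints in $U$, the claim shows that $Z$ lies inside $U$ and that all its other edges have level greater than $i$. So raising $f$ preserves (I4), and no other operation can violate (I4). If $f$ leaves $U$, the claim shows that no path of lighter edges joins its endpoints. So $f\in\MSF(H)$. By (M1), the other edges of $T$ stay in $\MSF(H)$.

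It remains to check the second part of (I1). A success in Step~2 of \textsc{Delete} restores the vertex set of the old tree. In Step~3, a failed search shows that $U$ spans a component. A successful one either restores the vertex set of the old tree or attaches $U$ to a large tree.

\medskip\noindent\textbf{Running time.}
By (I2) and (I3), there are $O(\log K)$ levels. For $i\ge1$ we store the Euler tour of each tree of $T_i$ in a balanced search tree \cite{HK99,HLT01}. These trees have at most $S$ vertices. So the following operations take time $O(\log K)$: a link, a cut, finding the tree of a vertex and its size, finding an edge of level $i$ in a tree, and finding the lightest incident sleeping edge of level $i$.

The trees of $T_0$ may be huge, but apart from links, cuts and tests of largeness we only need these operations on trees that are not large. We store the Euler tour of a tree of $T_0$ as a cyclic sequence with one item per vertex and two per edge. It is divided into segments, each kept in a balanced search tree and linked to its two neighbors. A segment has at most $6S$ items, and at least $3S$ unless it is the whole tour. A link or cut inserts or removes two items and changes $O(1)$ successors in the cyclic sequences. We split the segments at these places, relink them, and restore their sizes by $O(1)$ joins and splits. This takes time $O(\log K)$. A tree is not large exactly when its tour is a single segment with fewer than $3S-2$ items, and then all the operations above are available.

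Initialization takes time $O(h\log K)$. Each edge is raised $O(\log K)$ times, at a cost of $O(\log K)$ each. Apart from this, a deletion costs $O(\log K)$ per level. The total time is $O(h\log^2K)$. \qed

\section{Lower Bound: Proof of Theorem~\ref{thm:lb}}\label{sec:lb}

In the cell-probe model, the data structure keeps all its information in cells of $w=O(\log n)$ bits with $w$-bit addresses, and we count the cells that it reads or writes. The grid, the bit-reversal order and the use of separating sets below come from P\u{a}tra\c{s}cu and Demaine \cite{PD06}. What changes is the shape of the grid and the fact that verification is only approximate.

\thmlb*

\subsection{The hard sequence}

Let $\ell$ be the largest power of two with $\ell+2\le\min\{W/(16\eps),\sqrt n\}$, and let $R=\lfloor n/(\ell+2)\rfloor$. Then $\ell\ge2$, $\log\ell=\Omega(\log\kappa)$, $R\ell=\Theta(n)$ and $\log R=\Omega(\log n)$.

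We use columns $0,\dots,\ell+1$ of $R$ vertices each. Consecutive columns are joined by perfect matchings of weight-$1$ edges. We begin by inserting the identity matching between every two consecutive columns. For $0\le x<\ell$, let $\pi_x$ be the permutation given by the current matching between columns $x+1$ and $x+2$, and let $\sigma_x=\pi_x\circ\dots\circ\pi_0$. The graph consists of $R$ paths, and its MSF has weight $M_0=R(\ell+1)$.

For a permutation $\sigma$, the procedure $\textsc{Test}(x,\sigma)$ inserts, for every $i$, an edge of weight $W$ from vertex $i$ of column $0$ to vertex $\sigma(i)$ of column $x+2$. It then asks for the estimate $\overline M$ and deletes these edges again. It \emph{accepts} if $\overline M\le(1+\eps)M_0$.

\begin{claim}\label{cl:test}
If $\sigma=\sigma_x$, the test accepts. If the test accepts, then $\sigma$ and $\sigma_x$ agree in more than $R/2$ places.
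\end{claim}
\begin{proof}
After the $R$ paths are contracted, the new edges form the cycles of $\sigma_x^{-1}\sigma$. If $\sigma=\sigma_x$, they are all loops and $M=M_0$. A cycle of length $s\ge2$ contributes $s-1\ge s/2$ edges of weight $W$ to the MSF. So if the permutations differ in at least $R/2$ places, then $M\ge M_0+WR/4$. Since $\eps\le1/2$ and $\ell+1<W/(16\eps)$, we get $\overline M\ge(1-\eps)M_0+WR/8>(1+\eps)M_0$.
\end{proof}

The sequence has steps $t=0,\dots,\ell-1$. Let $x_t$ be obtained by reversing the $\log\ell$ bits of $t$. In step $t$ we replace $\pi_{x_t}$ by an independent, uniformly random permutation and then run $\textsc{Test}(x_t,\sigma_{x_t})$. There are $O(n)$ operations in all. Every deleted edge was inserted either at the beginning or in the same step, so it makes no difference below whether deletions come with pointers.

\subsection{The encoding argument}

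Place the steps at the leaves of a complete binary tree. Fix an inner node. Let $I$ and $J$ be the intervals of steps under its left and right child, each of length $s$. Let $P$ and $Q$ be the sets of cells probed during $I$ and during $J$.

\begin{claim}\label{cl:transfer}
$(2w+1)\,\E|P\cap Q|+2\,\E\big[|P|+|Q|\big]=\Omega(sR\log n)$.
\end{claim}
\begin{proof}
Fix the permutations chosen outside $I$. We encode the $s$ permutations chosen in $I$, which have entropy $s\log R!$.

By the bit-reversal order, the positions $x_t$ for $t\in I$ and for $t\in J$ alternate when sorted, starting with a position from $I$. So the permutation tested at the $r$-th position from $J$ is a product of known permutations and of those at the first $r$ positions from $I$. Hence the $s$ permutations tested during $J$ determine, one after another, those chosen in $I$. It suffices to let a decoder recover the former.

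The encoder and the decoder share an infinite sequence of independent, uniformly random sets of addresses. The message starts with two parts.
\begin{enumerate}
\item The addresses of the cells in $P\cap Q$ and their contents at the end of $I$. With a flag bit per cell, this takes $(2w+1)|P\cap Q|+1$ bits.
\item The index $z$ of the first shared set $Z$ that contains $P\setminus Q$ and is disjoint from $Q\setminus P$. Given $P$ and $Q$, the mean of $z$ is at most $2^{|P|+|Q|}$. A prefix-free code with at most $2\log z+1$ bits therefore has expected length at most $2(|P|+|Q|)+1$.
\end{enumerate}

The decoder can compute the memory at the start of $I$. For every candidate sequence of $s$ permutations, it simulates the steps of $J$ with the candidates as the tested permutations. These operations are legal whatever was chosen in $I$. When a simulation first probes a cell, the decoder uses the contents from part~1 if the cell is listed there. Otherwise it abandons the candidate if the cell is in $Z$, and it uses the contents from the start of $I$ if the cell is not in $Z$.

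In the last case the cell is not in $P$. So a simulation that is not abandoned is a true execution of the data structure after the actual steps of $I$. The correct sequence probes only cells of $Q$, so it is not abandoned, and all its tests accept. The decoder takes the first candidate that is not abandoned and whose tests all accept. By Claim~\ref{cl:test}, each of its permutations agrees with the correct one in more than $R/2$ places.

The encoder knows this candidate and finishes the message with corrections. For each permutation it marks $\lceil R/2\rceil$ correct places and describes the rest, using at most $R+1+\log(\lfloor R/2\rfloor!)$ bits. The whole message is prefix-free, so its expected length is at least $s\log R!$. The claim follows because
\[
\log R!-\log(\lfloor R/2\rfloor!)-R-1\ \ge\ \tfrac R2\log\tfrac R2-R-1\ =\ \Omega(R\log n).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lb}]
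Let $\Pi$ be the total number of probes. Charge a cell of $P\cap Q$ to its first probe during $J$. The previous probe to that cell took place during $I$, so the node is the lowest common ancestor of the steps of these two probes. Thus each probe is charged at most once, and the sum of $|P\cap Q|$ over all inner nodes is at most $\Pi$. The sum of $|P|+|Q|$ is at most $\Pi\log\ell$, and the sum of $s$ is $(\ell/2)\log\ell$. Adding up Claim~\ref{cl:transfer} gives
\[
(2w+1+2\log\ell)\,\E[\Pi]=\Omega(R\ell\log\ell\log n).
\]
Since $w$ and $\log\ell$ are $O(\log n)$, we obtain $\E[\Pi]=\Omega(n\log\kappa)$. Some sequence therefore requires this many probes.
\end{proof}

\end{document}
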